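# An Oppenheim theorem for cubic forms that degenerate to the chordal cubic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yukie proved that, under an auxiliary irrationality hypothesis, the real forms equivalent to the cubic invariant of binary quartics take dense values at primitive integer points. We prove a necessary and sufficient condition for density, and we extend it from Yukie's 22-dimensional family to a 29-dimensional family in the 35-dimensional space of cubic forms in five variables. A general member of the new family has a finite symmetry group. The family contains every real cubic form whose threefold has a real $A_6$ singularity.

## 1. Introduction

A real form is *irrational* if it is not a real multiple of a form with rational coefficients. Let

$$I=x_0x_4-4x_1x_3+3x_2^2,$$

$$J=\det\begin{pmatrix}x_0&x_1&x_2\\x_1&x_2&x_3\\x_2&x_3&x_4\end{pmatrix}=x_0(x_2x_4-x_3^2)-x_1^2x_4+2x_1x_2x_3-x_2^3 .$$

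These generate the invariants of the binary quartic $\sum\binom4i x_iX^{4-i}Y^i$. The threefold $J=0$ is called the chordal cubic. The substitution $a_i=\binom4i x_i$ turns the forms $Q$ and $F$ of [Y1] into $I$ and $432J$.

### Previous results

Let $g\in \mathrm{GL}_5(\mathbb R)$. Yukie [Y1, Theorem 0.2] proved that $J\circ g$ has dense values at primitive integer points if both $I\circ g$ and a certain point of a Grassmannian are irrational. In [Y2, Theorem 15] he removed the second hypothesis. This is the strongest result we know for these forms.

Kim and Oh [KO] recently treated forms equivalent to the full $n\times n$ determinant, which in degree three have nine variables. They prove density for all irrational ones, and asymptotic counts under a Diophantine hypothesis. Like Margulis's proof of the Oppenheim conjecture [Ma], these results use unipotent symmetries of the form. For arbitrary real cubic forms, small values are known only in a very large number of variables [Pi, Sc].

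### New results

Let $\mathcal P$ be the 15-dimensional real vector space spanned by the monomials $x_ix_jx_k$ with $i+j+k\ge 7$, and put

$$\mathcal F=\{(J+P)\circ g:\ P\in\mathcal P,\ g\in \mathrm{GL}_5(\mathbb R)\}.$$

**Theorem A.** *Let $F\in\mathcal F$. The values of $F$ at primitive points of $\mathbb Z^5$ are dense in $\mathbb R$ if and only if $F$ is irrational.*

This improves Yukie's theorem in two ways.

First, the hypothesis is optimal, and it is weaker than Yukie's even when $P=0$. For example, let $g(x)=(x_0+4\theta x_3,\,x_1+\theta x_4,\,x_2,x_3,x_4)$ with $\theta\notin\mathbb Q$. Then $I\circ g=I$, but the form

$$J\circ g=J+\theta(6x_2x_3x_4-4x_3^3-2x_1x_4^2)-\theta^2x_4^3$$

is irrational.

Second, $P$ is arbitrary. Yukie's forms make up one $\mathrm{GL}_5(\mathbb R)$-orbit, of dimension 22. The family $\mathcal F$ has dimension 29, and its general member has a finite stabilizer (Proposition 8). Such a form has no unipotent symmetry to which Ratner's theorem could be applied.

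Theorem A has the following geometric consequence. Recall that a threefold singularity has type $A_k$ if it is complex-analytically equivalent to $z_1^{k+1}+z_2^2+z_3^2+z_4^2=0$.

**Corollary B.** *Let $F$ be an irrational real cubic form in five variables. Suppose that the threefold $F=0$ has a real singular point of type $A_k$ with $k\ge6$. If $k=7$, suppose also that it contains no real projective plane through that point. Then the values of $F$ at primitive integer points are dense in $\mathbb R$.*

We also obtain a statement about an open set of cubic forms, which in particular includes nonsingular forms.

**Theorem C.** *For every nonempty open interval $U$, the form $J$ has a neighbourhood $\mathcal N$ in the space of all real cubic forms with the following property. If $F=f\circ g$ with $f\in\mathcal N$ and $g\in\mathrm{SL}_5(\mathbb R)$, then $F$ takes a value in $U$ at a primitive integer point, or $F$ vanishes on a two-dimensional rational subspace.*

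### Method

A diagonal flow $a_t$ degenerates $J+P$ to $J$. In the spirit of Dani [Da], we follow the lattice under this flow. If the trajectory has a limit point, we apply Ratner's theorem to the limit, and then an isolation argument of the kind introduced by Cassels and Swinnerton-Dyer [CS].

The main difficulty is that the trajectory may diverge. Proposition 5 restricts the ways in which this can happen when an interval is omitted. It forces one specific two-dimensional subspace to be rational, and we treat that case directly.

## 2. Notation and tools

Let $V=\mathbb R^5$, with standard basis $e_0,\dots,e_4$. A *2-plane* is a two-dimensional linear subspace. Let $\Delta\subset V$ be a lattice, with successive minima $\lambda_i(\Delta)$. A subspace is *$\Delta$-rational* if it is spanned by vectors of $\Delta$. A form is *$\Delta$-rational* if, in a basis of $\Delta$, it is a real multiple of a form with rational coefficients.

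Throughout, $U$ is a nonempty bounded open interval. The pair $(f,\Delta)$ *omits $U$* if $f(v)\notin U$ for all primitive $v\in\Delta$. This property passes to the intersection of $\Delta$ with any $\Delta$-rational subspace.

We use the following known theorems.

- **Ratner [Ra].** Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $W\subset G$ be generated by Ad-unipotent one-parameter subgroups. For each $x\in G/\Gamma$ there is a closed connected subgroup $K\supset W$ such that $\overline{Wx}=Kx$ and the stabilizer of $x$ in $K$ is a lattice in $K$.
- **Margulis [Ma]; see also [DM].** An irrational nondegenerate indefinite ternary quadratic form has dense values on $\mathbb Z^3$.
- **Hedlund [He].** If a lattice in $\mathbb R^2$ has no nonzero horizontal vector, its orbit under the horizontal shears is dense among the lattices of the same covolume.
- **Weyl.** If a real polynomial in one variable has an irrational coefficient other than its constant term, its values at integers are dense modulo 1.
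- **Mahler and Minkowski (see [Ca]).** A set of unimodular lattices on which $\lambda_1$ is bounded away from zero is relatively compact. Every unimodular lattice in $V$ has a basis with $|b_1|\le\dots\le|b_5|$, $|b_i|\asymp\lambda_i$ and $\prod|b_i|\asymp1$, with absolute implied constants.

**Lemma 1.** *Let $r\ge2$, and let $f_n\to0$ be cubic forms on $\mathbb R^r$ such that each $(f_n,\mathbb Z^r)$ omits $U$. Then $f_n=0$ for all large $n$.*

*Proof.* Otherwise, along a subsequence, $f_n=\delta_n^3g_n$ with $\delta_n\to0^+$ and $g_n\to g\ne0$. Choose $v,w$ forming part of a basis of $\mathbb Z^r$, with $g(v)\ne0$. Choose $s\in\mathbb R$ with $s^3g(v)\in U$, and integers $k_n$ with $\delta_nk_n\to s$. The vectors $k_nv+w$ are primitive, and

$$f_n(k_nv+w)=g_n(\delta_nk_nv+\delta_nw)\to s^3g(v)\in U.$$

This is a contradiction. ∎

## 3. The form $J$

Let $H\subset\mathrm{SL}(V)$ be the image of $\mathrm{SL}_2(\mathbb R)$ acting on binary quartics. Its Lie algebra $\mathfrak h$ is spanned by

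$$D=\operatorname{diag}(-2,-1,0,1,2),\qquad N_+e_i=(i+1)e_{i+1},\qquad N_-e_i=(5-i)e_{i-1},$$

where $e_{-1}=e_5=0$. A matrix $Z$ acts on forms by the derivation $(Zf)(x)=df_x(Zx)$.

As an $\mathfrak h$-module, $\mathfrak{sl}_5=W_3\oplus W_5\oplus W_7\oplus W_9$, where $W_d$ is irreducible of dimension $d$. Here $W_3=\mathfrak h$ and $W_3\oplus W_7=\mathfrak{so}(I)$. By [Y1, Proposition 5.7],

$$[W_5,W_5]=[W_9,W_9]=W_3\oplus W_7,\qquad [W_5,W_7]=[W_7,W_9]=W_5\oplus W_9 .$$

So the only subalgebras of $\mathfrak{sl}_5$ containing $\mathfrak h$ are $\mathfrak h$, $\mathfrak{so}(I)$ and $\mathfrak{sl}_5$.

The form $I$ has signature $(3,2)$, so $\mathrm{SO}(I)^\circ$ is transitive on each set $\{v\neq0: I(v)=m\}$. At the point $(m-3s^2,0,s,0,1)$ we have $I=m$ and $J=ms-4s^3$. Hence

$$J(\mathrm{SO}(I)^\circ v)=\mathbb R\quad\text{for every }v\ne0. \tag{1}$$

In particular the annihilator of $J$ in $\mathfrak{sl}_5$ is $\mathfrak h$. The annihilator in $\mathfrak{gl}_5$ is an $\mathfrak h$-submodule not containing the scalars, so it is also $\mathfrak h$.

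**Proposition 2.** *If $\Delta$ is unimodular and $(J,\Delta)$ omits $U$, then $J$ is $\Delta$-rational.*

*Proof.* Write $\overline{H\Delta}=K\Delta$ as in Ratner's theorem. Since $J$ is $H$-invariant and $U$ is open, $(J,k\Delta)$ omits $U$ for every $k\in K$. By (1), $K$ cannot contain $\mathrm{SO}(I)^\circ$. Thus $K=H$, and the stabilizer $\Gamma$ of $\Delta$ in $H$ is a lattice in $H$.

By the Borel density theorem, the $\Gamma$-invariant cubic forms are $H$-invariant, so they form the line $\mathbb RJ$. In a basis of $\Delta$, the elements of $\Gamma$ are integer matrices. Hence this line is defined by rational equations. ∎

**Lemma 3.**

(a) *$J$ does not vanish identically on any three-dimensional subspace of $V$.*

(b) *For each $u\ne0$, the quadratic form $\partial_uJ$ has rank at least 3.*

(c) *Let $u_1,\dots,u_4\in V$ be linearly independent, and put $p(y)=J(y_1u_1+y_2u_2+y_3u_3+u_4)$. Then $p$ is irreducible of degree 3 over $\mathbb R$, and there is $z\in\mathbb R^3$ with $p(z)=0$ and $\partial_1p(z)\ne0$.*

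*Proof.* We prove (a) and (b) over $\mathbb C$. In each case the counterexamples form a closed $\mathrm{SL}_2(\mathbb C)$-invariant subset of a Grassmannian or a projective space. If this subset is nonempty, Borel's fixed point theorem gives a counterexample that is stable under $N_-$.

The only nonzero $N_-$-stable subspaces are the spaces $\langle e_0,\dots,e_k\rangle$. But $J=-x_2^3$ on $\langle e_0,e_1,e_2\rangle$, and $\partial_{e_0}J=x_2x_4-x_3^2$ has rank 3. This proves (a) and (b).

For (c), let $E=\langle u_1,\dots,u_4\rangle$. By (a), $J|_E$ is nonzero and has no linear factor, so $p$ is irreducible of degree 3. A quadratic form vanishing on a hyperplane has rank at most 2, so $\partial_1p\neq0$ by (b). Thus $p$ and $\partial_1p$ are coprime.

Choose linear coordinates $(s,s')\in\mathbb R\times\mathbb R^2$ in which $p$ is a monic cubic in $s$. For generic $s'$, the polynomials $p$ and $\partial_1p$ have no common root in $s$, while $p$ has a real root. This gives $z$. ∎

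## 4. Convergent sequences of lattices

**Proposition 4.** *Let $f_n\to J$ be cubic forms, and let $\Delta_n\to\Delta$ be unimodular lattices. Suppose that each $(f_n,\Delta_n)$ omits $U$. Then, for all large $n$, the form $f_n$ is $\Delta_n$-rational and vanishes on a $\Delta_n$-rational 2-plane.*

*Proof.* Write $\Delta_n=\gamma_n\Delta$ with $\gamma_n\to1$. Replacing $f_n$ by $f_n\circ\gamma_n$, we may assume that $\Delta_n=\Delta$. Then $(J,\Delta)$ omits $U$, so $J$ is $\Delta$-rational by Proposition 2.

Call an endomorphism rational if its matrix in a basis of $\Delta$ is rational. Since $\mathfrak h$ is the annihilator of $J$, rational elements are dense in $\mathfrak h$.

The open set $\mathfrak h^+=\{Y\in\mathfrak h:\operatorname{tr}Y^2>0\}$ consists of the elements $Y=\mu\, hDh^{-1}$ with $\mu>0$ and $h\in H$. For such $Y$ we have $\operatorname{tr}Y^2=10\mu^2$, and

$$\ell_Y:=\ker\big(5Y^2-2\operatorname{tr}(Y^2)\,\mathrm{Id}\big)=h\langle e_0,e_4\rangle .$$

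This 2-plane depends continuously on $Y$, and $J$ vanishes on it. It is $\Delta$-rational when $Y$ is rational.

Suppose that a cubic form $f$ vanishes on $\ell_Y$ for all rational $Y\in\mathfrak h^+$. By continuity, it vanishes on the image of the map $H\times\langle e_0,e_4\rangle\to V$, $(h,v)\mapsto hv$. The differential of this map at $(1,e_0+e_4)$ has image $\langle e_0,e_1,e_3,e_4\rangle$, and $e_0+e_4$ is a smooth point of $J=0$. So $f$ vanishes on a nonempty open subset of the smooth real locus of $J=0$. Since $J$ is irreducible, $f\in\mathbb RJ$.

The space of cubic forms is finite-dimensional. Hence there are finitely many $\Delta$-rational 2-planes $\ell_1,\dots,\ell_m$ such that the cubic forms vanishing on all of them are exactly the multiples of $J$. Now $f_n|_{\ell_i}\to0$, so Lemma 1 gives $f_n|_{\ell_i}=0$ for all $i$ and all large $n$. Thus $f_n\in\mathbb RJ$, and both assertions follow. ∎

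## 5. Divergent sequences of lattices

**Proposition 5.** *Let $f_n\to J$ be cubic forms, and let $\Delta_n$ be unimodular lattices with $\lambda_1(\Delta_n)\to0$. Suppose that each $(f_n,\Delta_n)$ omits $U$. Then*

$$\lambda_2(\Delta_n)\to0,\qquad \liminf_n\lambda_3(\Delta_n)>0 .$$

*For all large $n$, the form $f_n$ vanishes on the 2-plane spanned by the vectors of $\Delta_n$ shorter than $\lambda_3(\Delta_n)$.*

*Proof.* Choose a basis $b_1,\dots,b_5$ of $\Delta_n$ as in §2, and put $r_i=|b_i|$. We suppress the dependence on $n$. Since $\prod r_i\asymp1$, every subsequence has a further subsequence along which $b_i/r_i\to u_i$, where $u_1,\dots,u_5$ is a basis of $V$. In the arguments by contradiction below, we pass to such subsequences freely.

Suppose that $r_3\to0$ along a subsequence. The coefficients of $f_n(k_1b_1+k_2b_2+k_3b_3)$ then tend to zero, so this form vanishes for large $n$ by Lemma 1. Hence $J$ vanishes on $\langle u_1,u_2,u_3\rangle$, contrary to Lemma 3(a). Thus $r_3\gg1$.

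It remains to prove that $r_2\to0$. The last assertion then follows from Lemma 1 applied to $\mathbb Zb_1+\mathbb Zb_2$.

Suppose instead that $r_2\gg1$ along a subsequence. Fix $\xi\in U$, and put

$$p_n(y)=f_n\Big(y_1\frac{b_1}{r_1}+y_2\frac{b_2}{r_2}+y_3\frac{b_3}{r_3}+\frac{b_4}{r_4}\Big).$$

Then $p_n\to p$, with $p$ as in Lemma 3(c). For real $k_i$ and $d>0$,

$$f_n(k_1b_1+k_2b_2+k_3b_3+db_4)=(dr_4)^3\,p_n\Big(\frac{k_1r_1}{dr_4},\frac{k_2r_2}{dr_4},\frac{k_3r_3}{dr_4}\Big). \tag{2}$$

After passing to a subsequence, one of the following two cases holds.

**Case 1: $r_1r_4^2\to0$.** Take $z$ as in Lemma 3(c). There are $\eta,\rho,c>0$ with the following property: for large $n$ and $|y_2-z_2|,|y_3-z_3|\le\rho$, the two numbers $p_n(z_1\pm\eta,y_2,y_3)$ have opposite signs and absolute values at least $c$.

Since $r_4\gg1$, we can fix a prime $d>2/\rho$ such that $c(dr_4)^3>|\xi|$ for all $n$. Since $r_2,r_3\le r_4$, we can choose integers $k_2,k_3$ with $d\nmid k_2$ and

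$$\Big|\frac{k_ir_i}{dr_4}-z_i\Big|\le \frac2d<\rho\qquad(i=2,3).$$

By the intermediate value theorem, (2) equals $\xi$ for some real $k_1$ with $|k_1r_1/(dr_4)-z_1|\le\eta$.

Rounding $k_1$ to an integer changes (2) by $O(d^2r_1r_4^2)=o(1)$. The resulting lattice vector is primitive because $\gcd(k_2,d)=1$. For large $n$ its value lies in $U$, a contradiction.

**Case 2: $r_1r_4^2\gg1$.** In the relation

$$(r_1r_4^2)\cdot r_2\cdot r_3\cdot(r_5/r_4)\asymp1,$$

all four factors are bounded below. Hence

$$r_2\asymp r_3\asymp1,\qquad r_4\asymp r_5\asymp r_1^{-1/2}\to\infty. \tag{3}$$

From now on we use only (3), and not the ordering of the $r_i$. So we may interchange $b_4$ with $b_5$, or $b_2$ with $b_3$.

Suppose that $(\partial_{u_1}J)(y_1u_1+y_2u_2+y_3u_3+u_j)$ were independent of $y$ for both $j=4$ and $j=5$. Then, in the basis $(u_i)$, the quadratic form $\partial_{u_1}J$ would involve only the last two coordinates, contrary to Lemma 3(b). After interchanging $b_4$ and $b_5$ if necessary, we may therefore assume that $\partial_1p$ is not constant.

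Put $R=r_4$, and take $z$ as in Lemma 3(c). Apply the implicit function theorem, with the coefficients of the polynomial as parameters. For large $n$ we obtain real-analytic functions $\psi,\psi_n$ on a fixed open disc about $(z_2,z_3)$ such that

$$p(\psi(y_2,y_3),y_2,y_3)=0,\qquad p_n(\psi_n(y_2,y_3),y_2,y_3)=\xi R^{-3}.$$

Moreover $\psi_n\to\psi$ locally uniformly, together with all derivatives.

The function $\psi$ is not a polynomial. Otherwise $y_1-\psi$ would divide the irreducible polynomial $p$, and $\partial_1p$ would be constant. It follows that $\partial_2^3\psi$ and $\partial_3^3\psi$ are not both constant. After interchanging $b_2$ and $b_3$ if necessary, $\partial_2^3\psi$ is not constant.

By (3), we may assume that $r_2^3/(r_1R^2)\to\kappa\in(0,\infty)$. Choose a point $y^*$ of the disc such that

$$\theta=\tfrac16\kappa\,\partial_2^3\psi(y^*)$$

is irrational. Choose integers $m_2,m_3$, depending on $n$, with $(m_2r_2/R,\,m_3r_3/R)\to y^*$. Define

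$$\phi_n(k)=\frac R{r_1}\,\psi_n\Big(\frac{(m_2+k)r_2}R,\frac{m_3r_3}R\Big).$$

By (2),

$$f_n\big(\phi_n(k)b_1+(m_2+k)b_2+m_3b_3+b_4\big)=\xi. \tag{4}$$

We have $\phi_n'''\to6\theta$ uniformly on bounded intervals. Pass to a subsequence along which $\phi_n(0)$, $\phi_n'(0)$ and $\phi_n''(0)/2$ converge modulo 1, to $\alpha$, $\beta$ and $\gamma$ respectively. By Taylor's formula, for each fixed integer $k$,

$$\phi_n(k)\to\alpha+\beta k+\gamma k^2+\theta k^3\pmod 1 .$$

Let $\varepsilon\in(0,1)$. By Weyl's theorem, there is an integer $k$ such that $\phi_n(k)$ is within $\varepsilon$ of an integer for all large $n$. Replace $\phi_n(k)$ in (4) by that integer. The resulting lattice vector is primitive, since the coefficient of $b_4$ is 1.

The arguments of $p_n$ that occur here tend to $(\psi(y^*),y^*)$. So, by (2) and (3), for large $n$ the value changes by $O(r_1R^2\varepsilon)=O(\varepsilon)$, with an implied constant independent of $k$ and $\varepsilon$. For small $\varepsilon$ the new value lies in $U$, a contradiction. ∎

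**Proof of Theorem C.** We may assume that $U$ is bounded. If the theorem fails, there are forms $f_n\to J$ and unimodular lattices $\Delta_n$ such that $(f_n,\Delta_n)$ omits $U$ and $f_n$ vanishes on no $\Delta_n$-rational 2-plane. Along a subsequence, either $\Delta_n$ converges or $\lambda_1(\Delta_n)\to0$. The first alternative contradicts Proposition 4, and the second contradicts Proposition 5. ∎

## 6. The case in which $\langle e_0,e_1\rangle$ is rational

The next lemma is a standard application of Ratner's theorem to affine lattices; compare Elkies and McMullen [EM].

**Lemma 6.** *Let $\Sigma\subset\mathbb R^2$ be a lattice with no nonzero horizontal vector. If $AB\ne0$, then $\varphi(x,y)=Ax+By^2+Cy+E$ has dense values on $\Sigma$.*

*Proof.* The maps

$$w_s(x,y)=\big(x-(2Bsy+Bs^2+Cs)/A,\ y+s\big)$$

preserve $\varphi$, and they form a unipotent one-parameter subgroup of $G=\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$. The group $G$ acts transitively on the space of translates of lattices having the covolume of $\Sigma$, and the stabilizer of $\Sigma$ is a lattice in $G$. By Ratner's theorem, the closure of $\{w_s\Sigma\}$ is $K\Sigma$ for a closed connected subgroup $K$ containing all $w_s$. Let $\mathfrak k$ be its Lie algebra.

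The projection to the space of lattices is proper. By Hedlund's theorem, it therefore maps $K\Sigma$ onto that three-dimensional space. Hence $\mathfrak k$ maps onto $\mathfrak{sl}_2$, and $\mathfrak k\cap\mathbb R^2$ is $0$ or $\mathbb R^2$.

In the first case $\mathfrak k$ is semisimple, so $K$ fixes a point of the affine plane by complete reducibility. This is impossible, because $w_1$ has no fixed point. Thus $K=G$.

It follows that $\bigcup_s w_s\Sigma$ is dense in $\mathbb R^2$. The image of this union under the surjective map $\varphi$ is $\varphi(\Sigma)$. ∎

**Proposition 7.** *Let $f=J+P$ with $P\in\mathcal P$. Suppose that $\ell=\langle e_0,e_1\rangle$ is $\Lambda$-rational and that $(f,\Lambda)$ omits $U$. Then $f$ is $\Lambda$-rational.*

*Proof.* Write $x'=(x_2,x_3,x_4)$. No monomial of $\mathcal P$ has degree two or more in $(x_0,x_1)$, and the only ones involving $x_0$ are $x_0x_3x_4$ and $x_0x_4^2$. Therefore

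$$f=x_0q_0(x')-x_1^2x_4+x_1q_1(x')+c(x'),\qquad q_0=x_2x_4-x_3^2+\alpha x_3x_4+\beta x_4^2, \tag{5}$$

with $q_1$ quadratic and $c$ cubic.

*Step 1: the line $\mathbb Re_0$ is $\Lambda$-rational.* Choose $w\in\Lambda$ whose image in $\Lambda/(\Lambda\cap\ell)$ is primitive and at which $x_4q_0\neq0$. Every vector of $w+(\Lambda\cap\ell)$ is primitive. By (5), $f(w+xe_0+ye_1)$ has the shape considered in Lemma 6. Its values on $\Lambda\cap\ell$ omit $U$, so $\Lambda\cap\mathbb Re_0\ne0$.

Choose a basis of $\Lambda$ whose first vector spans $\mathbb Re_0$ and whose first two vectors span $\ell$. In the resulting coordinates $(m,k,z)\in\mathbb Z\times\mathbb Z\times\mathbb Z^3$,

$$f=mQ(z)+k^2L(z)+kS(z)+C(z),$$

where $Q,L,S,C$ are forms of degrees $2,1,2,3$. Up to nonzero scalars, $Q$ and $L$ are the forms $q_0$ and $x_4$ on $V/\ell$. So $Q$ is nondegenerate and indefinite, $L\neq0$, and $Q|_{\ker L}$ has rank one. Note that $(m,k,z)$ is primitive whenever $z$ is.

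*Step 2: the form $Q$.* Varying $m$ shows that $|Q(z)|$ is at least the length of $U$ whenever $z$ is primitive and $Q(z)\ne0$. By homogeneity, $Q(\mathbb Z^3)$ is not dense. By Margulis's theorem, we may rescale $f$ and $U$ so that $Q$ has integer coefficients.

We now have the following principle.

(∗) Let $j\mapsto(k(j),z(j))$ be a polynomial map $\mathbb Z\to\mathbb Z\times\mathbb Z^3$. Suppose that every $z(j)$ is primitive and that $Q(z(j))$ is a nonzero constant $d$. Then all coefficients of the polynomial $f(0,k(j),z(j))$, except possibly its constant term, are rational.

Indeed, otherwise its values are dense modulo $d$ by Weyl's theorem. Varying $m$ then gives a value in $U$ at a primitive vector.

*Step 3: the forms $L$ and $S$.* Let $\mathcal Z$ be the set of primitive $z\in\mathbb Z^3$ with $Q(z)\neq0$. This set is Zariski dense. By linear algebra, a form taking rational values on $\mathcal Z$ has rational coefficients. Apply (∗) with $k(j)=j$ and constant $z\in\mathcal Z$. We conclude that $L$ and $S$ have rational coefficients.

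*Step 4: the form $C$.* The radical of $Q|_{\ker L}$ is now a rational isotropic line. Hence $\mathfrak{so}(Q)$ is isomorphic to $\mathfrak{sl}_2$ over $\mathbb Q$, and it is generated by two rational nilpotent matrices $M_1,M_2$. Scale them so that their entries are even integers. Then, for $j\in\mathbb Z$,

$$\exp(jM_i)=1+jM_i+j^2M_i^2/2$$

lies in $\mathrm{SL}_3(\mathbb Z)$ and preserves $Q$.

Apply (∗) with $k(j)=0$ and $z(j)=\exp(jM_i)z$, where $z\in\mathcal Z$. The coefficient of $j$ is $(M_iC)(z)$. So the forms $M_1C$ and $M_2C$ have rational coefficients.

The linear map $C\mapsto(M_1C,M_2C)$ on ternary cubic forms is defined over $\mathbb Q$. It is injective, because the $\mathfrak{so}(Q)$-invariant polynomials are the polynomials in $Q$. It therefore has a left inverse over $\mathbb Q$, and $C$ has rational coefficients. ∎

## 7. Proof of Theorem A

A multiple of a form with rational coefficients has a discrete set of values on $\mathbb Z^5$. This proves one implication.

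Conversely, suppose that the values of $F=(J+P)\circ g$ at primitive points are not dense. After scaling, we may assume that $\det g=1$. Put $f=J+P$ and $\Lambda=g\mathbb Z^5$. Then $(f,\Lambda)$ omits some interval $U$, and we must show that $f$ is $\Lambda$-rational.

Let $a_t=\exp(tD)$ and $f_t=f\circ a_{-t}$. Composition with $a_{-t}$ multiplies $x_ix_jx_k$ by $e^{(6-i-j-k)t}$. Hence $f_t\to J$ as $t\to+\infty$. Each pair $(f_t,a_t\Lambda)$ omits $U$.

Suppose that $\lambda_1(a_t\Lambda)$ does not tend to zero. Then $a_{t_n}\Lambda$ converges for some sequence $t_n\to\infty$. By Proposition 4, $f_{t_n}$ is $a_{t_n}\Lambda$-rational for large $n$. This says that $f$ is $\Lambda$-rational.

Suppose now that $\lambda_1(a_t\Lambda)\to0$. Apply Proposition 5 to arbitrary sequences $t_n\to\infty$. It gives $\lambda_2(a_t\Lambda)\to0$ and $\liminf\lambda_3(a_t\Lambda)>0$. It also shows that, for large $t$,

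$$\ell_t=\operatorname{span}\{v\in\Lambda:\ |a_tv|<\lambda_3(a_t\Lambda)\}$$

is a 2-plane on which $f$ vanishes.

Two independent vectors that satisfy this strict inequality at time $t$ also satisfy it at nearby times. So $\ell_t$ is locally constant, and hence equal to a fixed $\Lambda$-rational 2-plane $\ell$ for all large $t$. The covolume of $a_t(\Lambda\cap\ell)$ is at most $\lambda_1(a_t\Lambda)\lambda_2(a_t\Lambda)$, which tends to zero.

Choose a real basis of $\ell$ in echelon form:

$$v\in e_i+\langle e_0,\dots,e_{i-1}\rangle,\qquad v'\in e_j+\langle e_0,\dots,e_{j-1}\rangle,\qquad i<j.$$

Then $e^{(2-i)t}a_tv\to e_i$ and $e^{(2-j)t}a_tv'\to e_j$. The covolume above is therefore comparable to $e^{(i+j-4)t}$, so $i+j\le3$.

Since $f_t$ vanishes on $a_t\ell$, the form $J$ vanishes on $\langle e_i,e_j\rangle$. But $J(e_2)=J(e_0+e_3)=-1$, so the only possibility is $(i,j)=(0,1)$. Thus $\ell=\langle e_0,e_1\rangle$, and Proposition 7 completes the proof. ∎

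## 8. The family $\mathcal F$

**Proposition 8.** *The orbit of $J$ has dimension 22, and the semialgebraic set $\mathcal F$ has dimension 29. For $P$ in a nonempty Zariski open subset of $\mathcal P$, the stabilizer of $J+P$ in $\mathrm{GL}_5(\mathbb R)$ is finite.*

*Proof.* The annihilator of $J$ is $\mathfrak h$, so $\dim\mathfrak{gl}_5J=22$.

The dimension of $\mathcal F$ is the maximal rank of the map $(g,P)\mapsto(J+P)\circ g$. This is the maximum over $P$ of $\dim(\mathfrak{gl}_5(J+P)+\mathcal P)$. Strictly upper triangular matrices send $J+P$ into $\mathcal P$. Diagonal matrices contribute at most 4 dimensions modulo $\mathcal P$, since $DJ=0$. Strictly lower triangular matrices contribute at most 10. So the rank is at most $15+4+10=29$.

For a cubic form $f$, put $\pi(f)=f(s^4,s^3t,s^2t^2,st^3,t^4)$. This is an equivariant surjection onto the 13-dimensional space of binary forms of degree 12. The matrix defining $J$ has rank at most one at these points, so $dJ$ vanishes there. Hence $\mathfrak{gl}_5J\subset\ker\pi$, and equality holds by dimension.

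Take $P_0=x_2^2x_3+x_4^3$. The form $\pi(P_0)=t^7(s^5+t^5)$ has six distinct zeros in $\mathbb P^1(\mathbb C)$, so its annihilator in $\mathfrak{sl}_2$ is zero. The six-dimensional space $\pi(\mathcal P)$ consists of the forms divisible by $t^7$, and it does not contain $s\,\partial_t\pi(P_0)$. Therefore

$$\dim(\ker\pi+\mathfrak hP_0)=25,\qquad\dim(\ker\pi+\mathfrak hP_0+\mathcal P)\ge29 .$$

Let $\mathfrak r$ be a linear complement of $\mathfrak h$ in $\mathfrak{gl}_5$. For $\varepsilon\neq0$,

$$\mathfrak{gl}_5(J+\varepsilon P_0)=\mathfrak r(J+\varepsilon P_0)+\mathfrak hP_0 .$$

At $\varepsilon=0$ the right side is $\ker\pi+\mathfrak hP_0$. By semicontinuity of rank, for small $\varepsilon\ne0$ this space has dimension 25, and its sum with $\mathcal P$ has dimension at least 29. Thus $\dim\mathcal F=29$.

The condition $\dim\mathfrak{gl}_5(J+P)=25$ is Zariski open in $P$. It says that the stabilizer is a zero-dimensional algebraic group, and such a group is finite. ∎

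**Proof of Corollary B.** It suffices to show that $F\in\mathcal F$. Over $\mathbb C$, the link between these singularities and the chordal cubic is part of Allcock's study of cubic threefolds [Al]. We give the computation over $\mathbb R$.

The singularity has corank one. In suitable real coordinates the singular point is $e_0$, and

$$F=x_0q_0(y)+\alpha x_1^3+x_1^2l(y)+x_1q_1(y)+c(y),\qquad y=(x_2,x_3,x_4),$$

where $q_0,l,q_1,c$ have degrees $2,1,2,3$ and $q_0$ is nondegenerate. For small $s$, let $y(s)$ be the unique critical point near $0$ of $y\mapsto F(1,s,y)$. By the splitting lemma, $k+1$ is the order of vanishing of $\Phi(s)=F(1,s,y(s))$ at $s=0$. Thus $\Phi(s)=O(s^7)$.

Let $w$ be the critical point of $q_0+l$. Then

$$q_0(y)+s^2l(y)=q_0(y-s^2w)-s^4q_0(w).$$

It follows that $y(s)=s^2w+O(s^3)$ and

$$\Phi(s)=\alpha s^3-q_0(w)s^4+q_1(w)s^5+O(s^6).$$

So $\alpha=q_0(w)=q_1(w)=0$.

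If $w=0$, then $l=0$, and the threefold is singular along the line $y=0$. This is impossible, since the singularity is isolated. So $w$ is a nonzero real isotropic vector of $q_0$. Replace $F$ by $-F$ if necessary, which does not affect membership in $\mathcal F$. We can then choose the coordinates $y$ so that $w=e_2$ and $q_0=x_2x_4-x_3^2$. Now $l=-x_4$, and $q_1$ has no $x_2^2$ term. Hence

$$F=x_0(x_2x_4-x_3^2)-x_1^2x_4+2\beta x_1x_2x_3+\gamma x_2^3+P,$$

where $P\in\mathcal P$ does not involve $x_0$.

Substitute $x_0=1$, $x_1=s$ and $y=s^2e_2+s^3(y_2,y_3,y_4)$. Then $F$ becomes

$$s^6\,(y_2y_4-y_3^2+2\beta y_3+\tau y_4+\gamma)+O(s^7),$$

where $\tau$ is the coefficient of $x_1x_2x_4$. The expression in parentheses has a nondegenerate critical point, with critical value $\beta^2+\gamma$. Thus $\Phi(s)=(\beta^2+\gamma)s^6+O(s^7)$, and $\gamma=-\beta^2$.

If $\beta\ne0$, the substitution $(x_3,x_4)\mapsto(\beta x_3,\beta^2x_4)$ turns $F$ into an element of $\beta^2J+\mathcal P$. Since $\mathcal F$ is stable under nonzero scalars, $F\in\mathcal F$.

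It remains to exclude $\beta=\gamma=0$. In that case the threefold contains the real projective plane $x_3=x_4=0$, which passes through $e_0$. Let $\delta$ be the coefficient of $x_2^2x_3$.

If $\delta=0$, then modulo the ideal $(x_3,x_4)^2$ we have $F\equiv x_4\,(x_0x_2+q(x_1,x_2))$ for a quadratic form $q$. The threefold is then singular along a conic through $e_0$, which is impossible.

If $\delta\neq0$, then

$$F(1,s,s^2y_2,s^4y_3,s^6y_4)=s^8\big(y_4(y_2-1)-y_3^2+\delta y_2^2y_3\big)+O(s^9).$$

The expression in parentheses has the nondegenerate critical point $(1,\delta/2,-\delta^2)$, with critical value $\delta^2/4\ne0$. So $\Phi$ has order 8 and $k=7$. The plane $x_3=x_4=0$ then contradicts the hypothesis. ∎
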